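# Regularity and entropy production for scalar conservation laws: general fluxes, the exact constant, and a single entropy

Claude

*Autonomous unpublished manuscript*

**Abstract.** Lamy, Lorent and Peng proved that a bounded weak solution of $u_t+a(u)_x=0$ satisfying the Golse–Perthame regularity estimate has finite entropy production, provided $a$ is strictly convex and $a''$ is doubling. We remove both doubling and convexity: the implication holds, with the optimal cost and constant, for every $C^1$ flux that is affine on no interval. For strictly convex fluxes, and for a class of nonconvex fluxes containing the analytic ones, the converse holds and the regularity functional converges to the total entropy production. For strictly convex fluxes we also prove that if one uniformly convex entropy produces a signed measure, then all entropies do.

## 1. Introduction

### 1.1 Setting

Let $\Omega\subset\mathbb R^2$ be open, with points $z=(t,x)$. Let $u$ be a weak solution of
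$$u_t+a(u)_x=0\quad\text{in }\Omega$$
with values in a compact interval $I$. Except in Section 7, $a\in C^1(\mathbb R)$ is **nowhere affine**, that is, affine on no nondegenerate interval.

For $\eta\in C^2$ and $q'=\eta'a'$, put $\mu_\eta=\eta(u)_t+q(u)_x$. We use finite entropy production in the following form.

> **(FE)** There is a Radon measure $\nu\ge0$ on $\Omega$ with $|\mu_\eta|\le \|\eta''\|_{L^\infty(I)}\,\nu$ for all $\eta\in C^2$.

The least such measure, $\nu_u$, is the *total entropy production*. It is the $(t,x)$-marginal of the variation of the kinetic measure.

For $u_1\ne u_2$, let $\ell$ be the affine function equal to $a$ at $u_1$ and $u_2$. Put $g_v(u_1,u_2)=|\ell(v)-a(v)|$ if $v$ lies between $u_1$ and $u_2$, and $g_v=0$ otherwise. Define
$$D(u_1,u_2)=\int g_v(u_1,u_2)\,dv,\qquad c_\eta(u_1,u_2)=\int_{u_1}^{u_2}\eta''(v)\,(\ell-a)(v)\,dv .$$
All three quantities are set to $0$ when $u_1=u_2$. Thus $D$ is the area between the graph of $a$ and its chord.

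The Golse–Perthame cost is
$$\Delta(u_1,u_2)=\tfrac12\int_{u_1}^{u_2}\!\!\int_{u_1}^{u_2}|a'(v)-a'(w)|\,dv\,dw .$$
For convex $a$ we have $D=\Delta/2$. In general $D\le\Delta$, because
$$(u_2-u_1)(\ell-a)(v)=\int_{u_1}^v\!\int_v^{u_2}\big(a'(w')-a'(w)\big)\,dw'\,dw .$$

Consider the measures
$$\lambda_h=\frac1{|h|}\,D\big(u(t,x),u(t,x+h)\big)\,dx\,dt ,$$
with density $0$ where $(t,x+h)\notin\Omega$, and the regularity condition

> **(R)** $\ \limsup_{h\to0}\lambda_h(K)<\infty$ for every compact $K\subset\Omega$.

Since $\lambda_{-h}$ is a translate of $\lambda_h$, it suffices to treat $h>0$ in the proofs.

### 1.2 Previous results

* Golse and Perthame [GP] proved (FE) ⇒ (R) for convex fluxes.
* Lamy, Lorent and Peng [LLP, Theorem 1.2] proved that (R) implies finite entropy production if $a$ is strictly convex and $a''$ is locally doubling. They left open whether doubling is needed. For strictly convex $C^2$ fluxes, and assuming finite entropy production, they also bounded $|\mu_\eta|(U)$ by $C_0\|\eta''\|_\infty\limsup\lambda_h(U)$ with an unspecified absolute constant [LLP, Theorem 1.1].
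* For general $C^2$ fluxes, commutator estimates as in [DI, B+] give finite entropy production under $B^{1/3}_{3,\infty}$ regularity. This condition does not benefit from the vanishing of $a''$.
* Assuming (FE), the entropy production is concentrated on a rectifiable set. This is due to Marconi [M] for Burgers' equation, and to Ancona, Marconi and Talamini [AMT] for nondegenerate $C^2$ fluxes.
* For strictly convex fluxes, the *sign* condition $\mu_\eta\le0$ for one strictly convex entropy implies it for all convex entropies [P, DOW2, CC]. For Burgers' equation with $\mu_{u^2/2}$ only a *signed* measure, Lamy and Otto [LO] proved that the non-Lebesgue points have dimension at most one. I know of no earlier result deriving (FE) or (R) from that hypothesis. The analogous question for the eikonal equation is raised in [GL].

### 1.3 New results

A *curve* is the graph $\gamma=\{(t,\gamma(t)):t\in T\}$ of a Lipschitz function on a bounded open interval $T$, with closure in $\Omega$. For a Borel subset $B$ of a countable union of curves, put
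$$\tau(B)=\int\#\{x:(t,x)\in B\}\,dt.$$
We say that $u$ has *strong traces* $u^\pm$ on $\gamma$ if
$$\lim_{r\downarrow0}\frac1r\int_T\int_0^r|u(t,\gamma(t)\pm y)-u^\pm(t)|\,dy\,dt=0. \tag{1}$$

**Theorem A (no doubling, no convexity).** *Let $a\in C^1$ be nowhere affine. Then (R) implies (FE), and*
$$\nu_u(U)\le\liminf_{h\to0}\lambda_h(U)\qquad\text{for every open }U\subset\Omega. \tag{2}$$
*Moreover, $u$ has strong traces on every curve, and there is a countable union of curves $\Gamma$ such that*
$$\mu_\eta=c_\eta(u^-,u^+)\,\tau|_\Gamma,\qquad \nu_u=D(u^-,u^+)\,\tau|_\Gamma. \tag{3}$$

Taking $U=(0,T)\times(-R,R)$ recovers [LLP, Theorem 1.2] without the doubling hypothesis. A single jump between any two states gives equality in (2) on such rectangles, so neither the constant nor the cost can be lowered. For $a(v)=v^3$, the cost $D$ is comparable to $|u_1-u_2|^3(|u_1|+|u_2|)$.

**Theorem B (one entropy suffices).** *Let $a\in C^1$ be strictly convex, and let $\eta_0\in C^2$ satisfy $\eta_0''>0$ on $I$. If $\mu_{\eta_0}$ is a signed Radon measure, then (FE) and (3) hold, and*
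$$\nu_u=|\mu_{u^2/2}|\le\frac{|\mu_{\eta_0}|}{\min_I\eta_0''}.$$

Say that $a\in C^1$ has **finite type** if there is a locally finite, possibly empty, set $S\subset\mathbb R$ such that:

* $a'$ is strictly monotone on each component of $\mathbb R\setminus S$;
* on a punctured neighbourhood of each $s\in S$, $a$ is $C^2$ and $|a''(v)|$ is comparable to $|v-s|^{\beta}$ for some $\beta=\beta(s)>-1$.

All strictly convex $C^1$ fluxes and all non-affine real-analytic fluxes have finite type.

**Theorem C (converse and exact limit).** *If $a$ has finite type, then (FE) and (R) are equivalent. When they hold, $\lambda_h\to\nu_u$ weakly-$*$ as $h\to0$.*

Theorems B and C together give the following.

**Corollary.** *For every strictly convex $C^1$ flux, (R), (FE) and the condition that $\mu_{u^2/2}$ is a Radon measure are equivalent. When they hold,*
$$\frac{\Delta(u(t,x),u(t,x+h))}{|h|}\,dx\,dt\ \overset{*}{\rightharpoonup}\ 2\,|\mu_{u^2/2}| .$$
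*In particular, a bounded weak solution of Burgers' equation has local $B^{1/3}_{3,\infty}$ regularity in the $x$ direction if and only if $\mu=(u^2/2)_t+(u^3/3)_x$ is a Radon measure. In that case*
$$\frac{|u(t,x+h)-u(t,x)|^3}{|h|}\,dx\,dt\ \overset*\rightharpoonup\ 12\,|\mu|.$$

### 1.4 Method

The structure theorems of [M, AMT] assume (FE), which here is the conclusion. We work instead with the Hamilton–Jacobi potential of $u$. Lemma 1 bounds each Kruzhkov entropy production of an *arbitrary* bounded weak solution by the failure of the Hamilton–Jacobi equation on sub- and superdifferentials. Under the hypotheses of Theorem A or B, this failure is confined to a set of $\sigma$-finite length, and that is enough to compute the entropy production.

The use of the potential and the test function of Section 5 come from [DOW2, LO]. Obtaining traces by blow-up and a Liouville theorem follows [V, DOW1]. Section 6 uses a weighted form of the interaction identity of [GP].

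We use three standard facts; see [Ma, Theorems 6.2 and 7.7] for the first two.

* An $\mathcal H^1$-measurable set of finite measure has density zero at $\mathcal H^1$-a.e. point outside it.
* Such a set meets a.e. line $\{t=\text{const}\}$ in a finite set.
* Projections of Borel sets are Lebesgue measurable and $\mathcal H^1$-measurable.

## 2. The potential and its defect

Put $P(v)=(-a(v),v)$ and $H(p)=p_1+a(p_2)$. On every simply connected open subset of $\Omega$ there is a locally Lipschitz function $\phi$, unique up to a constant, with $\nabla\phi=P(u)$. Let $L\ge1$ be a bound for $|P|$ on $I$.

Let $\partial^-\phi(z)$ be the set of $p\in\mathbb R^2$ such that
$$\phi(z+y)\ge\phi(z)+p\cdot y-o(|y|).$$
Put $\partial^+\phi=-\partial^-(-\phi)$ and $\partial\phi=\partial^-\phi\cup\partial^+\phi$. These sets do not depend on the choice of $\phi$, and their elements satisfy $|p|\le L$. If both $\partial^\pm\phi(z)$ are nonempty, then $\partial\phi(z)$ is a single point. The set $\{(z,p):p\in\partial\phi(z)\}$ is Borel, as one sees by writing the definition with countably many quantifiers.

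With $\sup\emptyset=0$, define the *defect*
$$\theta_v(z)=\sup\{|H(p)|:p\in\partial\phi(z),\ p_2=v\},\qquad E_\delta=\{z:\sup_v\theta_v(z)>\delta\}.$$
Each $E_\delta$ is the projection of a Borel set. We call $u$ **tame** if $\mathcal H^1(E_\delta\cap K)<\infty$ for every $\delta>0$ and every compact $K\subset\Omega$.

We will use the following observation twice. Let $X$ be a compact interval, let $f\in C^1(X)$, and put $M(t)=\min_{x\in X}(\phi(t,x)-f(x))$. The function $M$ is $L$-Lipschitz. If $M'(t)$ exists and the minimum is attained at an interior point $x$, then
$$(M'(t),f'(x))\in\partial^-\phi(t,x). \tag{4}$$
Indeed, $\phi(s,y)\ge M(s)+f(y)$, with equality at $(t,x)$. The same holds for maxima and $\partial^+$.

The Kruzhkov entropies, their fluxes and their productions are
$$k_v=(u-v)_+,\qquad l_v=\mathbf 1_{u>v}\,(a(u)-a(v)),\qquad m_v=\partial_tk_v+\partial_xl_v .$$
We have $m_v=0$ for $v\notin I$, and Taylor's formula gives
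$$\mu_\eta=\int_I\eta''(v)\,m_v\,dv\quad\text{in }\mathcal D'(\Omega). \tag{5}$$

**Lemma 1.** *Fix $v$. Let $e\ge0$ be a Borel function vanishing outside a countable union of curves, with $e\tau$ locally finite. Suppose that, for a.e. $t$, we have $\theta_v(t,x)\le e(t,x)$ for all $x$. Then $m_v$ is a measure and $|m_v|\le e\tau$.*

*Proof.* The statement is local. Put $w=\phi-vx+a(v)t$, so that $k_v=(w_x)_+$ and $l_v=-\mathbf 1_{w_x>0}\,w_t$ a.e.

Take a rectangle $R=[t_1,t_2]\times[x_-,x_+]\subset\Omega$ such that, for a.e. $t$, the function $w$ is differentiable at $(t,x_\pm)$ with gradient $P(u)-P(v)$. Almost every choice of $x_\pm$ has this property. At these points $w_x=0$ implies $w_t=0$. Put
$$V(t)=\int_{x_-}^{x_+}(w_x)_+\,dx,\qquad V_n(t)=\max_A\int_Aw_x(t,x)\,dx,$$
where $A$ ranges over unions of at most $n$ closed subintervals of $[x_-,x_+]$. The last integral is an alternating sum of at most $2n$ values of $w$. Hence the maximum is attained and $V_n$ is Lipschitz. Also $V_n(t)\uparrow V(t)$ for every $t$.

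Fix a time $t$ at which the following hold, as they do for a.e. $t$:

* the above property of $(t,x_\pm)$, and the inequality $\theta_v(t,\cdot)\le e(t,\cdot)$;
* every $V_n$ is differentiable;
* $s\mapsto\min_Xw(s,\cdot)$ and $s\mapsto\max_Xw(s,\cdot)$ are differentiable for every compact interval $X\subset(x_-,x_+)$ with rational endpoints.

Write a maximizer $A_n$ for $V_n(t)$ as a disjoint union of nondegenerate closed intervals.

*Interior endpoints.* Let $x_j$ be the endpoints of $A_n$ in $(x_-,x_+)$. By maximality, right endpoints are local maxima of $w(t,\cdot)$ and left endpoints are local minima. Choose disjoint rational intervals $X_j\subset(x_-,x_+)$, with $x_j$ in the interior of $X_j$, on which these extrema are global. Let $M_j(s)$ be the corresponding maximum or minimum of $w(s,\cdot)$ on $X_j$. Moving each $x_j$ within $X_j$ gives
$$V_n(s)\ge\sum_j\pm M_j(s)+\mathbf 1_{A_n}(x_+)\,w(s,x_+)-\mathbf 1_{A_n}(x_-)\,w(s,x_-),$$
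with equality at $s=t$. So the two sides have the same derivative at $t$. By (4), $(M_j'(t)-a(v),v)\in\partial\phi(t,x_j)$, and therefore $|M_j'(t)|\le\theta_v(t,x_j)$. Thus
$$\big|V_n'(t)-\mathbf 1_{A_n}(x_+)w_t(t,x_+)+\mathbf 1_{A_n}(x_-)w_t(t,x_-)\big|\le\Theta(t):=\sum_{x_-<x<x_+}e(t,x). \tag{6}$$

*Boundary terms.* If $w_x(t,x_+)<0$, then $x_+\notin A_n$, since otherwise we could gain by moving this endpoint to the left.

If $w_x(t,x_+)>0$, choose $\rho>0$ with $w(t,y)<w(t,x_+)$ for $y\in[x_+-\rho,x_+)$. Suppose $x_+\notin A_n$. Then $A_n$ misses $[x_+-\rho,x_+]$, since otherwise we could gain by moving its last endpoint to $x_+$. Hence
$$V_n(t)\le V(t)-\big(w(t,x_+)-w(t,x_+-\rho)\big),$$
which fails for large $n$.

The same reasoning applies at $x_-$. So in all cases $\mathbf 1_{A_n}(x_\pm)w_t(t,x_\pm)=-l_v(t,x_\pm)$ for large $n$.

*Conclusion.* By (6), the functions $|V_n'(t)+l_v(t,x_+)-l_v(t,x_-)|$ are bounded by the integrable function $\Theta+C$, and their upper limit is at most $\Theta$ a.e. The reverse Fatou lemma gives
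$$\Big|V(t_2)-V(t_1)+\int_{t_1}^{t_2}\big(l_v(t,x_+)-l_v(t,x_-)\big)\,dt\Big|\le(e\tau)(R).$$
For squares of side $2r$, this says that $|m_v*\mathbf 1_{[-r,r]^2}|\le(e\tau)*\mathbf 1_{[-r,r]^2}$ a.e. Divide by $4r^2$ and let $r\to0$. ∎

## 3. Structure of tame solutions

**Lemma 2 (stability).** *Let $\phi_k$ be $L$-Lipschitz functions converging uniformly to $\psi$ on an open rectangle. Suppose that their defect sets satisfy $\mathcal H^1(E_\delta(\phi_k))\to0$ for every $\delta>0$. Then $H=0$ on $\partial\psi(z)$ for every $z$.*

*Proof.* We treat $p\in\partial^-\psi(0)$, with $\psi(0)=0$. The case of $\partial^+$ is symmetric. Fix $\kappa\in(0,1)$. For small $r$ put
$$X=[-r,r],\qquad f(x)=p_2x-\kappa x^2/r,\qquad s=\kappa r/(8L).$$
Let $M_k(t)$ and $M(t)$ be the minima over $X$ of $\phi_k(t,\cdot)-f$ and $\psi(t,\cdot)-f$.

For small $r$ we have $\psi(0,\pm r)-f(\pm r)\ge\kappa r/2$, whereas $\psi(0,0)-f(0)=0$. Hence, for $|t|\le s$ and large $k$, the minimum $M_k(t)$ is attained in the interior of $X$.

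Since $|f'-p_2|\le2\kappa$, (4) gives $|M_k'(t)+a(p_2)|\le\delta+C\kappa$ for a.e. such $t$ outside the projection of $E_\delta(\phi_k)$. That projection has measure tending to zero, and $|M_k'|\le L$. Letting $k\to\infty$ and then $\delta\to0$, we get
$$M(\pm s)-M(0)\le\mp s\,a(p_2)+C\kappa s .$$
On the other hand, $M(0)\le0$ and $M(\pm s)\ge\pm p_1s-o(r)$. So $|H(p)|\le C\kappa+o(r)/s$. Let $r\to0$ and then $\kappa\to0$. ∎

**Lemma 3 (Liouville theorem).** *Let $\psi$ be Lipschitz on one of the half-planes $\{\pm(x-\sigma t)\ge0\}$, with $\psi(t,\sigma t)=ct$. Suppose that $H=0$ on $\partial\psi(z)$ at every interior point $z$. Then $\psi(z)=P(\alpha)\cdot z$ for some $\alpha$ satisfying $\sigma\alpha-a(\alpha)=c$.*

*Proof.* Replace $\psi$ by $\psi(t,\sigma t\pm x)-ct$ and $a(v)$ by $a(\pm v)\mp\sigma v+c$. We may then assume that the half-plane is $\{x\ge0\}$ and that $\psi(t,0)=0$.

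At points of differentiability, $\psi_t=-a(\psi_x)$. So $U=\psi_x$ is a bounded weak solution with zero defect. By Lemma 1 with $e=0$, all its productions $m_v$ vanish. Differentiating in $v$ from the right gives
$$(\partial_t+a'(v)\partial_x)\mathbf 1_{U>v}=0\qquad\text{for every }v.$$

The open set $\{a\ne0,\ a'\ne0\}$ is dense, because $a$ is nowhere affine. Let $N$ be a countable dense subset of it. There are measurable sets $A_v\subset\mathbb R$ such that, for all $x>0$ outside a null set,
$$\mathbf 1_{U(t,x)>v}=\mathbf 1_{A_v}\big(t-x/a'(v)\big)\quad\text{for a.e. }t\text{ and all }v\in N. \tag{7}$$
As $x\to0$, the right side converges to $\mathbf 1_{A_v}$ in $L^1_{\rm loc}(dt)$. The function $U$ is a uniform limit of finite linear combinations of the $\mathbf 1_{U>v}$, $v\in N$. Therefore $U(\cdot,x)$ has an essential limit $U_0$ in $L^1_{\rm loc}$.

Since $a(U(\cdot,x))=-\psi_t(\cdot,x)\to0$ in distributions, we have $a(U_0)=0$ a.e. For $v\in N$ it follows that $U_0\neq v$ a.e., and hence that $A_v=\{U_0>v\}$ up to a null set. If $U_0$ is a constant $\alpha$, then (7) gives $U=\alpha$, and we are done.

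Suppose that $U_0$ is not constant. Its essential infimum and supremum are zeros of $a$, so between them lies a bounded component $(\alpha,\beta)$ of $\{a\ne0\}$. For all $v\in N\cap(\alpha,\beta)$ the set $A_v$ is one and the same set $A$, and $\mathbf 1_A$ is not a.e. constant.

For $v<v'$ in $N\cap(\alpha,\beta)$, (7) and $\mathbf 1_{U>v'}\le\mathbf 1_{U>v}$ give
$$\mathbf 1_A(t)\le\mathbf 1_A(t+xd)\quad\text{for a.e. }t\text{ and a.e. }x>0,\qquad d=\frac1{a'(v')}-\frac1{a'(v)} .$$
So $\mathbf 1_A$ is essentially nondecreasing if $d>0$, and essentially nonincreasing if $d<0$. The two signs cannot both occur, so $1/a'$ is monotone on $N\cap(\alpha,\beta)$. It is therefore bounded on the intersection of $N$ with each compact subinterval. By density and continuity, $a'$ has no zero in $(\alpha,\beta)$. This contradicts Rolle's theorem. ∎

**Lemma 4 (weak traces).** *Let $u$ be tame and let $\gamma$ be a curve. For a.e. $t\in T$, with $z=(t,\gamma(t))$ and $\sigma=\gamma'(t)$, there are $u^\pm\in I$ such that*
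$$\phi(z+y)=\phi(z)+P(u^\pm)\cdot y+o(|y|)\quad\text{for }\pm(y_2-\sigma y_1)\ge0, \tag{8}$$
$$\sigma u^\pm-a(u^\pm)=\tfrac{d}{dt}\phi(t,\gamma(t)). \tag{9}$$
*At such a point, $\theta_v(z)\le g_v(u^-,u^+)$ for every $v$.*

*Proof.* For a.e. $t$, the derivatives $\sigma$ and $c=\frac d{dt}\phi(t,\gamma(t))$ exist, and
$$\mathcal H^1\big((E_{1/j}\setminus\gamma)\cap B_r(z)\big)=o(r)\quad\text{for every }j\in\mathbb N.$$
Put $\phi_r(y)=(\phi(z+ry)-\phi(z))/r$. By the Arzelà–Ascoli theorem, every sequence $r\to0$ has a subsequence along which $\phi_r$ converges locally uniformly. Any limit $\psi$ satisfies $\psi(s,\sigma s)=cs$.

A compact rectangle disjoint from the line $\{y_2=\sigma y_1\}$ misses the rescaled curve for small $r$. So Lemma 2 applies on it. By Lemma 3, $\psi(y)=P(\alpha^\pm)\cdot y$ on the two half-planes, with $\sigma\alpha^\pm-a(\alpha^\pm)=c$.

The possible values of $\alpha^\pm$ are the cluster values, as $r\to0$, of the continuous $I$-valued function $r\mapsto\pm\phi_r(0,\pm1)$. They form an interval on which $a$ is affine, hence a single point. This proves (8) and (9).

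If $p\in\partial\phi(z)$, then (8) forces $p_1+\sigma p_2=c$, with $p_2$ between $u^-$ and $u^+$. By (9),
$$|H(p)|=|a(p_2)-(\sigma p_2-c)|=g_{p_2}(u^-,u^+).\qquad∎$$

The values $u^\pm$ are the one-sided $x$-derivatives of $\phi$ at $z$. They are therefore Borel functions of $z$ and do not depend on the curve.

**Lemma 5.** *Let $u$ be tame. There is a countable union of curves $\Gamma$ with the following property: for a.e. $(t,v)$, we have $\theta_v(t,x)=0$ whenever $(t,x)\in\Omega\setminus\Gamma$.*

*Proof.* We first use the classical argument for the rectifiability of corner points. Take $n\in\mathbb N$ and $p,p'\in\mathbb Q^2$ with $\varepsilon:=|p_2-p_2'|/4>0$. Let $G$ be the set of $z$ such that $B_{1/n}(z)\subset\Omega$ and
$$\phi(z+y)-\phi(z)\ge\max(p\cdot y,\,p'\cdot y)-\varepsilon|y|\quad\text{for }|y|<1/n .$$
If $z,z+y\in G$ and $|y|<1/n$, adding the two inequalities gives $|(p-p')\cdot y|\le2\varepsilon|y|$. Hence $|y_2|\le C|y_1|$, and $G$ is covered by countably many curves.

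The countably many sets $G$ cover all points at which $\partial^-\phi$ has two elements with different second components. Argue in the same way for $\partial^+\phi$. We obtain a countable union of curves $\Gamma$ such that, for $z\notin\Gamma$, at most one $v$ has $\theta_v(z)>0$.

The set
$$Z=\{(t,v):\theta_v(t,x)>0\text{ for some }x\text{ with }(t,x)\in\Omega\setminus\Gamma\}$$
is the projection of a Borel set, so it is measurable. By tameness, $\bigcup_jE_{1/j}$ has a countable slice at a.e. time $t$. For such $t$, the section of $Z$ is countable. By Fubini's theorem, $Z$ is null. ∎

**Proposition 6.** *Let $u$ be tame, and suppose that on every curve the values $u^\pm$ of Lemma 4 are strong traces. With $\Gamma$ from Lemma 5, put $\omega=D(u^-,u^+)\,\tau|_\Gamma$.*

1. *If $\mu_\eta$ is a Radon measure, then $\mu_\eta|_\Gamma=c_\eta(u^-,u^+)\,\tau|_\Gamma$.*
2. *Every weak-$*$ limit $\lambda$ of $\lambda_h$ along a sequence $h\to0$ satisfies $\lambda\ge\omega$.*
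3. *If $\omega$ is locally finite, then (FE) and (3) hold.*

*Proof.* It suffices to prove 1 and 2 on each curve $\gamma\subset\Gamma$, since $\Gamma$ is a countable disjoint union of Borel pieces of such curves.

1. Test $\mu_\eta$ with the Lipschitz function $\zeta(t)(1-|x-\gamma(t)|/r)_+$, where $\zeta\in C_c^1(T)$, and let $r\to0$. By (1), the density of $\mu_\eta|_\gamma$ with respect to $\tau$ is
$$q(u^+)-q(u^-)-\gamma'\big(\eta(u^+)-\eta(u^-)\big)=\int_{u^-}^{u^+}\eta'\,(a'-\gamma')\,dv.$$
If $u^-\neq u^+$, then $\gamma'$ is the slope of the chord, by (9). Integrating by parts gives $c_\eta(u^-,u^+)$.

2. The function $D$ is uniformly continuous on $I^2$ and vanishes on the diagonal. So (1) gives
$$\frac1h\int_T\int_{-3h}^{3h}\Big|D\big(u(t,\gamma+y),u(t,\gamma+y+h)\big)-D(u^-,u^+)\mathbf 1_{(-h,0)}(y)\Big|\,dy\,dt\to0. \tag{10}$$
Hence $\lambda\ge\omega|_\gamma$.

3. By Tonelli's theorem, $g_v(u^-,u^+)\tau|_\Gamma$ is locally finite for a.e. $v$. By Lemmas 4 and 5, for a.e. $v$ we may apply Lemma 1 with $e=g_v(u^-,u^+)\mathbf 1_\Gamma$. Then (5) gives $|\mu_\eta|\le\|\eta''\|_{L^\infty(I)}\,\omega$.

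So (FE) holds with $\nu_u\le\omega$, and part 1 gives the formula for $\mu_\eta$. Finally, $D=\sup_j|c_{\eta_j}|$ on $I^2$ if the $\eta_j''$ are dense in the unit ball of $C(I)$. Hence $\nu_u=\omega$. ∎

To prove tameness we use the following criterion. Write $Q_r(z)=z+(-r,r)^2$.

**Lemma 7.** *Let $\Lambda_r\geq0$ be measures with $\limsup_{r\to0}\Lambda_r(K)<\infty$ for every compact $K\subset\Omega$. Suppose that for each $\delta>0$ there is $c>0$ such that every $z\in E_\delta$ satisfies*
$$\Lambda_r(Q_r(z))\ge cr\quad\text{for all sufficiently small }r\text{ (depending on }z). \tag{11}$$
*Then $u$ is tame.*

*Proof.* Let $K'\subset\Omega$ be a compact neighbourhood of $K$. Let $E^j$ be the set of $z\in E_\delta\cap K$ for which (11) holds for all $r<1/j$.

For small $r$, a maximal disjoint family of squares $Q_r(z_i)$ with $z_i\in E^j$ has at most $\Lambda_r(K')/(cr)$ members. The squares $Q_{2r}(z_i)$ cover $E^j$. So
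$$\mathcal H^1(E^j)\le Cc^{-1}\limsup_{r\to0}\Lambda_r(K').$$
Since $E^j\uparrow E_\delta\cap K$ and $\mathcal H^1$ is a regular outer measure, the same bound holds for $E_\delta\cap K$. ∎

## 4. Proof of Theorem A

Assume (R). The function $D$ is continuous, and it is positive off the diagonal because $a$ is nowhere affine. So for every $\kappa>0$ there is $C_\kappa$ with
$$|s-s'|\le\kappa+C_\kappa D(s,s')\qquad(s,s'\in I). \tag{12}$$

**Step 1: $u$ is tame.** We check (11) for $\Lambda_r=\frac1{2r}\int_0^{2r}\lambda_h\,dh$.

Suppose it fails for some $\delta$. Then for each $k$ there are $z_k$ and $p^k\in\partial\phi(z_k)$ with $|H(p^k)|>\delta$, and there are arbitrarily small $r_k$ with $\Lambda_{r_k}(Q_{r_k}(z_k))<r_k/k$. Passing to a subsequence, assume $p^k\in\partial^-\phi(z_k)$; the other case is symmetric. Put
$$\phi_k(y)=\frac{\phi(z_k+r_ky)-\phi(z_k)}{r_k},\qquad u_k(y)=u(z_k+r_ky).$$
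Choose $r_k$ so small that $\phi_k(y)\ge p^k\cdot y-1/k$ on $Q_1(0)$. Along a subsequence, $\phi_k\to\psi$ uniformly and $p^k\to p$, with $|H(p)|\ge\delta$.

A change of variables gives
$$\int_{(-1,1)^3}D\big(u_k(t,x),u_k(t,x')\big)\,dx\,dx'\,dt\le\frac{8\,\Lambda_{r_k}(Q_{r_k}(z_k))}{r_k}\to0 .$$
By (12), $u_k-\bar u_k(t)\to0$ in $L^1(Q_1(0))$, where $\bar u_k(t)=\frac12(\phi_k(t,1)-\phi_k(t,-1))$ is the spatial mean. These means converge uniformly to some $\bar u(t)$.

Thus $u_k\to\bar u$ strongly and $\nabla\psi=P(\bar u(t))$. Equality of mixed derivatives shows that $\bar u$ is constant. Then $P(\bar u)\cdot y=\psi(y)\ge p\cdot y$ near $0$. So $p=P(\bar u)$ and $H(p)=0$, a contradiction.

**Step 2: the traces are strong.** Let $K\subset\Omega$ be a compact neighbourhood of the closure of a curve $\gamma$. Fix $n\in\mathbb N$, and put $\rho=r/n$ and $X_j(t)=\gamma(t)+((j-1)\rho,j\rho)$ for $1\le j\le n$.

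By (8), for a.e. $t$ the mean $\bar u_j(t)$ of $u(t,\cdot)$ on $X_j(t)$ tends to $u^+(t)$ as $r\to0$. By (12),
$$\frac1r\int_T\sum_j\int_{X_j}|u-\bar u_j|\,dx\,dt\le\kappa|T|+\frac{2C_\kappa}{r\rho}\int_0^\rho h\,\lambda_h(K)\,dh\le\kappa|T|+\frac{C_\kappa}n\sup_{0<h<\rho}\lambda_h(K).$$
Let $r\to0$, then $n\to\infty$, then $\kappa\to0$. This gives (1) for $u^+$. The proof for $u^-$ is the same.

**Step 3: conclusion.** Given an open set $U$, choose a sequence $h\to0$ realizing $\liminf\lambda_h(U)$. By (R), along a subsequence $\lambda_h$ converges weakly-$*$ to a Radon measure $\lambda$. Proposition 6(2) gives $\omega\le\lambda$, so $\omega$ is locally finite. Proposition 6(3) then gives (FE) and (3). Finally,
$$\nu_u(U)=\omega(U)\le\lambda(U)\le\liminf_{h\to0}\lambda_h(U).\qquad∎$$

## 5. Proof of Theorem B

Write $\eta=\eta_0$, $c_0=\frac12\min_I\eta''$ and $C_a=\max_I|a'|$.

**Step 1: $u$ is tame.** We check (11) for $\Lambda_r=|\mu_\eta|$. Let $p\in\partial\phi(z)$ with $|H(p)|>\delta$.

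For small $y$, the increment $\phi(z+y)-\phi(z)$ lies between $\min_IP\cdot y$ and $\max_IP\cdot y$. Hence $p$ belongs to the convex hull of $P(I)$. Since $a$ is convex,
$$p=P(v)-(d,0)\quad\text{with }v\in I,\ d>\delta .$$

For a constant $\kappa>0$, put
$$\tilde\eta(s)=\eta(s)-\eta(v)-\eta'(v)(s-v),\qquad\tilde q(s)=\int_v^s\tilde\eta'a',\qquad\Sigma(s)=\big(\tilde\eta(s)+\kappa,\ \tilde q(s)\big).$$
Then $\operatorname{div}\Sigma(u)=\mu_\eta$, and
$$\Sigma(s)\cdot(P(s)-p)=\Big[(s-v)\tilde q(s)-\tilde\eta(s)\big(a(s)-a(v)\big)\Big]+d\,\tilde\eta(s)+\kappa\big(d-a(s)+a(v)\big).$$
The bracket equals
$$\frac12\int_v^s\!\!\int_v^s\big(\eta'(\xi)-\eta'(\xi')\big)\big(a'(\xi)-a'(\xi')\big)\,d\xi\,d\xi'\ge0.$$
For $s\in I$, the other terms sum to at least $\delta c_0(s-v)^2+\kappa\delta-\kappa C_a|s-v|$. Choosing $\kappa=2c_0\delta^2/C_a^2$, we obtain
$$\Sigma(s)\cdot(P(s)-p)\ge\kappa\delta/2=:2c_1\qquad(s\in I). \tag{13}$$

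Fix $\varepsilon\in(0,1)$ with $\varepsilon\max_I|\Sigma|\le c_1$ for all $v\in I$. Translate so that $z=0$ and $\phi(0)=0$. Put $W(y)=\pm(\phi(y)-p\cdot y)$, with the upper sign if $p\in\partial^-\phi(0)$ and the lower sign otherwise. For small $r$ we have $W\ge-\varepsilon|y|/2$ on $B_r$. On $B_r$ define
$$\zeta=\big(\varepsilon r/4-W-\varepsilon|y|\big)_+ .$$
This function is Lipschitz, is supported in $\overline B_{r/2}$, and is at most $\varepsilon r/4$. It is positive on the ball of radius $\varepsilon r/(8L+4)$. By (13),
$$\pm\int\zeta\,d\mu_\eta=\int_{\{\zeta>0\}}\Sigma(u)\cdot\Big(P(u)-p\pm\varepsilon\frac y{|y|}\Big)\,dy\ge c_1\,|\{\zeta>0\}| .$$
So $|\mu_\eta|(B_r)\ge cr$, with $c>0$ independent of $z\in E_\delta$. Lemma 7 applies.

**Step 2: the traces are strong.** Let $\gamma$ be a curve. For a.e. small $y$,
$$\int_T\big(\gamma'u-a(u)\big)(t,\gamma(t)+y)\,dt$$
is the increment of $t\mapsto\phi(t,\gamma(t)+y)$ over $T$. By the continuity of $\phi$ and (9), it tends to $\int_T(\gamma'u^\pm-a(u^\pm))\,dt$ as $y\to0$.

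By (8), $\frac1r\int_0^ru(t,\gamma(t)\pm y)\,dy\to u^\pm(t)$ boundedly for a.e. $t$. Combining the two limits gives
$$\frac1r\int_T\int_0^r\Big(a(u)-a(u^\pm)-a'(u^\pm)(u-u^\pm)\Big)\,dy\,dt\to0,$$
where $u$ is evaluated at $(t,\gamma(t)\pm y)$. By strict convexity, the integrand is a continuous function of $(u,u^\pm)$ that is positive off the diagonal. It therefore satisfies an inequality like (12), and (1) follows.

**Step 3: conclusion.** Since $a$ lies below its chords, $|c_\eta|\ge2c_0D$ and $|c_{u^2/2}|=D$. Proposition 6(1) gives $2c_0\,\omega\le|\mu_\eta|$, so $\omega$ is locally finite. Proposition 6(3) gives (FE) and (3). In particular $\nu_u=\omega=|\mu_{u^2/2}|$. ∎

## 6. Proof of Theorem C

Theorem A gives (R) ⇒ (FE). Assume now (FE), and write $\nu=\nu_u$.

**Step 1: a localized cost.** Put $b(v)=v+\frac12\min\{1,\operatorname{dist}(v,S)\}$, with $\operatorname{dist}(v,\emptyset)=\infty$. Then $\frac12\le b'\le\frac32$ a.e. For $v\notin S$, the function $a'$ is strictly monotone on $[v,b(v)]$. Let $\varsigma(v)=1$ if it is increasing there, and $\varsigma(v)=-1$ otherwise.

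For $u_1\le u_2$, and symmetrically otherwise, define
$$\tilde\Delta(u_1,u_2)=\iint_{\{u_1<v<w<u_2,\ w<b(v)\}}|a'(w)-a'(v)|\,dw\,dv .$$
We claim that
$$D\le C\tilde\Delta\quad\text{on }I^2. \tag{14}$$

Both functions are continuous and positive off the diagonal, so it suffices to work near a point $(s,s)$. If $u_1<u_2\le b(u_1)$, then $\tilde\Delta=\Delta\ge D$. This settles the case $s\notin S$.

Let $s\in S$, say $s=0$. Near $0$, the remaining case is $u_2-u_1>|u_1|/2$. Then $R:=\max(|u_1|,|u_2|)\le3(u_2-u_1)$. So $[u_1,u_2]$ contains $[2R/3,R]$ or $[-R,-2R/3]$. For either of these intervals, $\tilde\Delta=\Delta\ge cR^{3+\beta}$. On the other hand, $D(u_1,u_2)\le\Delta(-R,R)\le CR^{3+\beta}$. This proves (14).

**Step 2: the interaction estimate.** For $h>0$ write
$$[f](t,x)=f(t,x+h)-f(t,x),\qquad\mathcal Af(t,x)=\int_x^{x+h}f(t,y)\,dy,$$
so that $\partial_x\mathcal Af=[f]$. Let $\zeta\ge0$ be Lipschitz with compact support, and suppose that $Z_h=\operatorname{supp}\zeta+(\{0\}\times[0,h])$ lies in $\Omega$. We claim that, with $C=C(a,I)$,
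$$\int\zeta\,d\lambda_h\le C\big(\|\zeta\|_\infty+h\|\nabla\zeta\|_\infty\big)\,\nu(Z_h)+C\iint|\nabla\zeta|\,|[u]|\,dx\,dt. \tag{15}$$

In this step, $k_v$, $l_v$, $m_v$ and $\chi_v=\mathbf 1_{u>v}$ are replaced by their convolutions in $(t,x)$ with a standard mollifier $\rho_\varepsilon$. They are then smooth in $(t,x)$. The first three are locally Lipschitz in $v$, and
$$\partial_vk=-\chi,\qquad\partial_vl=-a'\chi,\qquad\chi_t+a'\chi_x=-\partial_vm .$$
By (5), (FE) and duality, $\int|m_v|\,dv\le\nu*\rho_\varepsilon$ pointwise. Put
$$F_v=\varsigma(v)\int_v^{b(v)}\chi_w\,dw,\qquad G_v=\varsigma(v)\int_v^{b(v)}a'(w)\chi_w\,dw,$$
$$n_v=\partial_tF_v+\partial_xG_v=\varsigma(v)\,(m_v-m_{b(v)}).$$
The function $F$ vanishes for $v\in S$, so it is Lipschitz in $v$ despite the jumps of $\varsigma$. We have $|F|+|\partial_vF|\le C$ and $\int|n_v|\,dv\le3\,\nu*\rho_\varepsilon$.

Start from the Jacobian identity
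$$(\partial_t\mathcal AF)\,[\chi]-[F]\,\partial_t\mathcal A\chi=\partial_t\big(\mathcal AF\,[\chi]\big)-\partial_x\big(\mathcal AF\,\partial_t\mathcal A\chi\big).$$
Substitute $\partial_t\mathcal AF=\mathcal An-[G]$ and $\partial_t\mathcal A\chi=-a'[\chi]-\partial_v\mathcal Am$, and integrate in $v$. Since $[\chi]$ and $m$ vanish for $v\notin I$, integration by parts in $v$ produces no boundary terms. We obtain
$$\begin{aligned}\int\big([G]-a'[F]\big)[\chi]\,dv={}&\int\big(\mathcal An\,[\chi]-[\partial_vF]\,\mathcal Am\big)\,dv-\partial_t\int\mathcal AF\,[\chi]\,dv\\&-\partial_x\int\big(a'\mathcal AF\,[\chi]-(\mathcal A\partial_vF)\,\mathcal Am\big)\,dv .\end{aligned}$$

The left side equals
$$\iint_{v<w<b(v)}|a'(w)-a'(v)|\,[\chi_w][\chi_v]\,dw\,dv.$$
As $\varepsilon\to0$, it converges in $L^1_{\rm loc}$ to $\tilde\Delta(u(t,x),u(t,x+h))$.

On the right side we have
$$|[\chi]|\le1,\qquad|\mathcal AF|+|\mathcal A\partial_vF|\le Ch,\qquad\int|[\chi]|\,dv\le|[u]|*\rho_\varepsilon.$$
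Tested against $\zeta/h$, the right side is therefore at most
$$C\big(\|\zeta\|_\infty+h\|\nabla\zeta\|_\infty\big)\int_{Z_h}\nu*\rho_\varepsilon+C\iint|\nabla\zeta|\,\big(|[u]|*\rho_\varepsilon\big).$$
Let $\varepsilon\to0$. Since $Z_h$ is compact, (14) yields (15).

In particular (R) holds. So Theorem A and Proposition 6 apply to $u$, and $\nu=\omega$.

**Step 3: the limit.** Let $\lambda$ be any weak-$*$ limit of $\lambda_h$ along a sequence $h\downarrow0$. Proposition 6(2) gives $\lambda\ge\nu$.

Since $[u]\to0$ in $L^1_{\rm loc}$, (15) gives $\int\zeta\,d\lambda\le C\|\zeta\|_\infty\,\nu(\operatorname{supp}\zeta)$. Hence $\lambda\le C\nu$, and $\lambda$ is concentrated on $\Gamma$. It remains to prove $\lambda\le\nu$ on each curve $\gamma\subset\Gamma$.

Take $\zeta\in C_c^1(\Omega\cap(T\times\mathbb R))$ with $0\le\zeta\le1$. Take a Lipschitz function $\varphi:\mathbb R\to[0,1]$ equal to $0$ on $[-2,2]$ and to $1$ outside $(-3,3)$. Put
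$$\zeta_h=\zeta\;\varphi\big((x-\gamma(t))/h\big).$$
By (10), $\int(\zeta-\zeta_h)\,d\lambda_h\to\int_\gamma\zeta\,d\nu$. We apply (15) to $\zeta_h$, using three facts.

* For small $h$, $\|\zeta_h\|_\infty+h\|\nabla\zeta_h\|_\infty\le C_\gamma$, with $C_\gamma$ independent of $\zeta$.
* The set $\operatorname{supp}\zeta_h+(\{0\}\times[0,h])$ does not meet $\gamma$.
* $\iint|\nabla\zeta_h|\,|[u]|\to0$. Indeed, the part of $\nabla\zeta_h$ of size $1/h$ is supported in $\{2h\le|x-\gamma(t)|\le3h\}$. There $x$ and $x+h$ lie on the same side of the curve, so (1) applies.

It follows that
$$\int\zeta\,d\lambda\le\int_\gamma\zeta\,d\nu+C\,C_\gamma\,\nu(\operatorname{supp}\zeta\setminus\gamma).$$
Given a compact set $K\subset\gamma$, take $\zeta=1$ on $K$ and let the supports shrink to $K$. This gives $\lambda(K)\le\nu(K)$.

Thus $\lambda=\nu$. Since the limit does not depend on the sequence, $\lambda_h\overset*\rightharpoonup\nu_u$. ∎

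## 7. Convex fluxes with corners or affine pieces

If one gives up the sharp constant, the commutator argument of [LLP] can be completed for every convex flux. This covers fluxes excluded above, and it gives a short independent answer to the doubling question.

**Proposition 8.** *Let $a:\mathbb R\to\mathbb R$ be any convex function, and assume (R). Then every $\mu_\eta$ is a Radon measure. For every open $U\subset\Omega$, and with an absolute constant $C$,*
$$|\mu_\eta|(U)\le C\,\|\eta''\|_{L^\infty(I)}\limsup_{h\to0}\lambda_h(U).$$

*Proof.* Let the subscript $\varepsilon$ denote mollification in $x$ at scale $\varepsilon$, and put $R_\varepsilon=(a(u))_\varepsilon-a(u_\varepsilon)$. The function $u_\varepsilon$ is locally Lipschitz, and
$$\eta(u_\varepsilon)_t+q(u_\varepsilon)_x=-\eta'(u_\varepsilon)\,\partial_xR_\varepsilon.$$
Since $R_\varepsilon\to0$ in $L^1_{\rm loc}$, we get $\mu_\eta=\lim\eta''(u_\varepsilon)\,R_\varepsilon\,\partial_xu_\varepsilon$ in distributions.

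On $I$, the flux $a$ is an affine function plus a superposition of the functions $(\cdot-s)_+$ with weight $a''(ds)$. Hence
$$R_\varepsilon=\int\min\big\{((u-s)_+)_\varepsilon,\ ((s-u)_+)_\varepsilon\big\}\,a''(ds).$$

Let $X_s$ and $Y_s$ be the means of $(u-s)_+$ and $(s-u)_+$ over $\{t\}\times[x-\varepsilon,x+\varepsilon]$. For every $s$,
$$|\partial_xu_\varepsilon|=|\partial_x(u-s)_\varepsilon|\le C(X_s+Y_s)/\varepsilon.$$
Use this bound inside the integral, with the same $s$. Since $(X+Y)\min(X,Y)\le2XY$,
$$R_\varepsilon|\partial_xu_\varepsilon|\le\frac C\varepsilon\int X_sY_s\,a''(ds)=\frac C{4\varepsilon^3}\iint_{[-\varepsilon,\varepsilon]^2}D\big(u(t,x+y),u(t,x+y')\big)\,dy\,dy' .$$
The equality follows from
$$2D(u_1,u_2)=\int\big((u_1-s)_+(s-u_2)_++(u_2-s)_+(s-u_1)_+\big)\,a''(ds).$$
So, for small $\varepsilon$, the integral of $R_\varepsilon|\partial_xu_\varepsilon|$ over a compact subset of $U$ is at most $C\sup_{0<|h|\le2\varepsilon}\lambda_h(U)$. Let $\varepsilon\to0$. ∎

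## References

[AMT] F. Ancona, E. Marconi, L. Talamini, *On the structure of entropy dissipation and regularity for quasi-entropy solutions to 1d scalar conservation laws and to isentropic Euler system with γ = 3*, arXiv:2601.03739.

[B+] C. Bardos, P. Gwiazda, A. Świerczewska-Gwiazda, E. S. Titi, E. Wiedemann, *Onsager's conjecture in bounded domains for the conservation of entropy and other companion laws*, arXiv:1902.07120.

[CC] G. Cao, G.-Q. Chen, *Minimal entropy conditions for scalar conservation laws with general convex fluxes*, arXiv:2212.11430.

[DI] C. De Lellis, R. Ignat, *A regularizing property of the 2D-eikonal equation*, Comm. Partial Differential Equations 40 (2015).

[DOW1] C. De Lellis, F. Otto, M. Westdickenberg, *Structure of entropy solutions for multi-dimensional scalar conservation laws*, Arch. Ration. Mech. Anal. 170 (2003).

[DOW2] C. De Lellis, F. Otto, M. Westdickenberg, *Minimal entropy conditions for Burgers equation*, Quart. Appl. Math. 62 (2004).

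[GL] F. Ghiraldin, X. Lamy, *Optimal Besov differentiability for entropy solutions of the eikonal equation*, arXiv:1802.01373.

[GP] F. Golse, B. Perthame, *Optimal regularizing effect for scalar conservation laws*, Rev. Mat. Iberoam. 29 (2013); arXiv:1112.2309.

[LLP] X. Lamy, A. Lorent, G. Peng, *On optimal regularity estimates for finite-entropy solutions of scalar conservation laws*, arXiv, July 2022.

[LO] X. Lamy, F. Otto, *On the regularity of weak solutions to Burgers' equation with finite entropy production*, arXiv:1704.07633.

[M] E. Marconi, *The rectifiability of the entropy defect measure for Burgers equation*, arXiv:2004.09932.

[Ma] P. Mattila, *Geometry of Sets and Measures in Euclidean Spaces*, Cambridge University Press, 1995.

[P] E. Yu. Panov, *Uniqueness of the solution of the Cauchy problem for a first order quasilinear equation with one admissible strictly convex entropy*, Math. Notes 55 (1994).

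[V] A. Vasseur, *Strong traces for solutions of multidimensional scalar conservation laws*, Arch. Ration. Mech. Anal. 160 (2001).
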